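\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\def\snh{\operatorname{snh}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\ot{\otimes}
\def\CC{\mathbb C}
\def\ZZ{\mathbb Z}
\def\St{\mathbb S}
\def\A{\mathcal A}
\def\H{\mathcal H}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\def\cN{\mathcal N}
\def\cF{\mathcal F}
\def\wb{\mathsf b}
\def\wc{\mathsf c}
\def\wd{\mathsf d}
\def\bt{\mathbf t}
\def\by{\mathbf y}
\def\la{\lambda}
\def\av#1{\langle #1\rangle}
\def\stat#1#2{\medskip\noindent{\bf #1.} {\it #2}\medskip}
\def\proof{\noindent{\it Proof.} }
\def\qed{\hfill$\square$\medskip}

\title{\bf Elliptic Vertex Operators in the Scaling Limit\\
and the Critical Exponent of the Heisenberg Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
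The correlation function of the order parameter of the XYZ chain, or of the
eight-vertex model, is studied near the critical line. It is proved to be
comparable to $\min(n,\xi)^{-\eta}$, uniformly in the correlation length $\xi$,
with $\eta=1-\pi^{-1}\arccos\Delta$, for every $-1<\Delta<1$. This gives the
Luther--Peschel power law, up to constant factors, in the ground states of the
massless XXZ chain which are limits of XYZ ground states. The type I vertex
operators of the elliptic algebra are realized as bounded operators on the half
chain, and the exponent is extracted from their difference equations in the
scaling limit.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper deals with the long distance behaviour of the massless Heisenberg chain
\begin{equation}\label{xxz}
H_{XXZ}=\sum_j\big(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}
+\Delta\,\sigma^z_j\sigma^z_{j+1}\big),\qquad \Delta=\cos\mu,\quad 0<\mu<\pi .
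\end{equation}
In 1975 Luther and Peschel \cite{LP} predicted that
$(-1)^n\av{\sigma^x_1\sigma^x_{n+1}}$ decays as $n^{-\eta}$ with
$\eta=1-\mu/\pi$. We prove upper and lower bounds of this order for all $\mu$.
They are proved for the XYZ chain, uniformly up to the critical line, and so they
pass to the ground states of (\ref{xxz}) reached from it.

The law is classical for free fermions, $\Delta=0$ \cite{Mc}. We know of no proof
for any other $\Delta$. The constructive renormalization group gives power laws
for small $\Delta$ and for observables which are local in the fermions
\cite{BM,BFM}. The Bethe ansatz derivation \cite{KKMST} relies on unproved
assumptions about the summation of form factors, and the amplitude \cite{L2} is a
conjecture. Convergence of the six-vertex height function to the Gaussian free
field is proved in \cite{DKLM} in the range corresponding to
$1/2\le\Delta\le1$. Recent results on the ground states of (\ref{xxz}) can be
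found in \cite{Ry}.

Our tools come from the algebraic approach to these models. Jimbo, Miwa and
Nakayashiki \cite{JMN} introduced half-line vertex operators for the eight-vertex
model by a heuristic argument. They solved a difference equation for the
two-point function and obtained the Baxter--Kelland formula \cite{BK}. The
elliptic algebra ${\cal A}_{q,p}(\widehat{\mathfrak{sl}}_2)$ was proposed in
\cite{FIJKMY} to account for these operators, and its intertwiners were
constructed as formal series in \cite{JKOS}. Its scaling limit was studied by
Khoroshkin, Lebedev and Pakuliak \cite{KLP} and by Jimbo, Konno and Miwa
\cite{JKM}, as the symmetry of the sine-Gordon model and of the chain
(\ref{xxz}). It is pointed out in \cite{KLP} that the traces used in these
computations lack a rigorous definition. We define them on the lattice and
estimate them uniformly in the scaling limit.

The idea is the following. A spin operator is a product of two vertex operators.
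We pull their spectral parameters apart, and the product stays bounded. On the
other hand, its component on states of energy less than $e^{-L}$ obeys
essentially the scalar equation of \cite{JMN}, as long as both parameters are
within the distance $L$ from the origin. The solution of this equation grows
exponentially. Therefore the component was small at the start, and this is the
upper bound. For the lower bound one has to show that the growing solution is
really present. The use of asymptotics of such bilinear expressions to describe
local fields goes back to Lukyanov \cite{L1}.

The paper is organized as follows. In the first section we fix the notation and
state the theorem. Sections 2 and 3 are preparatory. There we prove the spectral
gap and construct the vertex operators with the properties predicted in
\cite{JMN,FIJKMY}. We include the proofs because we have no published reference
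for them; for the six-vertex case of Baxter's formulas see \cite{FK}. In Section
4 we pass to the scaling limit and prove the upper bound. Section 5 is devoted to
the lower bound. Two computations with the $R$-matrix are gathered in the
Appendices.

\section{The Model and the Main Theorem}

\subsection{The $R$-matrix}

Let $K,K'$ be the complete elliptic integrals of modulus $0<k<1$. Fix
$0<\mu<\pi$ and put $\la=\mu K'/\pi$, $\snh u=-i\,{\rm sn}(iu,k)$,
\[
R(u)=\begin{pmatrix}1&0&0&\wd\\0&\wb&\wc&0\\0&\wc&\wb&0\\ \wd&0&0&1\end{pmatrix},
\qquad \wb=k\snh u\,\snh(\la-u),\quad \wc=\frac{\snh(\la-u)}{\snh\la},\quad
\wd=\frac{\snh u}{\snh\la}.
\]
This is Baxter's solution of the Yang--Baxter equation \cite[Ch.~10]{Ba}, written
for the ferroelectric regime. If $\mathsf P$ is the permutation, then
$R(0)=\mathsf P$, $R_{12}=R_{21}=R^t$, $R(u)^*=R(\bar u)$ and
\[
R(u)R(-u)=\varrho(u):=1-\wd(u)^2,\qquad R(\la-u)=R(u)^{t_1},\qquad
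R(u+2iK)=\sigma^z_1R(u)\sigma^z_1 .
\]
We identify $\CC^2\ot\CC^2$ with the matrix algebra $M_2$ by
$e_a\ot e_b\mapsto e_{ab}$. Then $1,\sigma^z,\sigma^x,\sigma^y$ are eigenvectors
of $\check R=\mathsf PR$ with the eigenvalues
\[
r_0=1+\wd,\qquad r_z=1-\wd,\qquad r_x=\wc+\wb,\qquad r_y=\wc-\wb .
\]

Let $\St=\{0\le\Re u\le\la\}$. If $y(u)=\sum y_ne^{\pi nu/K}$ is holomorphic near
the imaginary axis and real on it, then
\[
y^\sharp(u)=\sum_{n\in\ZZ}\frac{y_ne^{\pi nu/K}}{1+e^{\pi n\la/K}}
\]
is holomorphic near $\St$ and satisfies $y^\sharp(u)+y^\sharp(u+\la)=y(u)$ and
$y^\sharp(\la-\bar u)=\overline{y^\sharp(u)}$. Put
$\kappa=\exp(\log\varrho)^\sharp$. Then $\kappa(\la-u)=\kappa(u)$,
$\kappa(u)\kappa(-u)=\varrho(u)$ and $\kappa(0)=1$. A hat means that every
$R$-matrix is divided by $\kappa$. The matrix $\hat R(u)$ is unitary for
imaginary $u$.

On a ring of $N$ sites, with an auxiliary space $h$, let
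$\cT(u)=R_{hN}(u)\cdots R_{h1}(u)$ and $T_N(u)=\tr_h\cT(u)$. The transfer
matrices $T_N(u)$ commute, and $T_N(0)$ is the shift. By the crossing symmetry
and the maximum principle,
\begin{equation}\label{adj}
\hat\cT_{ab}(u)^*=\hat\cT_{ab}(\la-\bar u),\qquad
\|\hat\cT_{ab}(u)\|\le1\qquad(u\in\St).
\end{equation}
The XYZ Hamiltonian is
\[
H_N=-T_N(0)^{-1}T_N'(0)=-\frac12\sum_j\big(J_x\sigma^x_j\sigma^x_{j+1}
+J_y\sigma^y_j\sigma^y_{j+1}+J_z\sigma^z_j\sigma^z_{j+1}\big)+{\rm const},
\]
where $J_{x,y}=k\snh\la\pm1/\snh\la$ and $J_z=(J_x^2+(1-k)^2)^{1/2}$.

\subsection{The theorem}

Put
\[
\eta=1-\mu/\pi,\qquad \ell=\pi K/\la,\qquad \xi=e^{\ell}.
\]
As $k\to1$, $\xi$ is comparable to $(J_z-J_x)^{-\pi/2\mu}$, which is the order of
the correlation length found in \cite{JKMc}. (In \cite{KLP} the letters $\eta$
and $\xi$ have another meaning.)

\stat{Theorem 1}{For every $0<\mu<\pi$ there are $k_0<1$, $n_0$ and $C$ with the
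following property. Let $k_0\le k<1$, and let $\omega$ be any limit point, as
$N\to\infty$, of ground states of $H_N$. Then
\[
C^{-1}\min(n,\xi)^{-\eta}\ \le\ \omega(\sigma^z_1\sigma^z_{n+1})\ \le\
C\min(n,\xi)^{-\eta}\qquad\mbox{for all } n\ge n_0 .
\]}

As $k\to1$ we have $J_x/J_z\to1$ and $J_y/J_z\to-\cos\mu$. Rotate every second
spin by $\pi$ about the $y$ axis and relabel the axes. Then the interaction tends
to a positive multiple of that in (\ref{xxz}), and every limit point of the
states $\omega$ is a ground state of $H_{XXZ}$.

\stat{Corollary 2}{For every $-1<\Delta<1$, each ground state of $H_{XXZ}$
obtained in this way satisfies
\[
C^{-1}n^{-\eta}\le(-1)^n\av{\sigma^x_1\sigma^x_{n+1}}\le Cn^{-\eta},\qquad
\eta=1-\pi^{-1}\arccos\Delta,\quad n\ge n_0 .
\]}

{\bf Remark.} The proof applies equally to the leading eigenvectors of $T_N(u)$,
$0<u<\la$, since they lie in the range of the projection $\Pi_N$ of Proposition
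4. So Theorem 1 also describes the correlation of two vertical arrows in a row of
the eight-vertex model.

\section{The Transfer Matrix}

In this section and the next one the constants may depend on $k$ and $\mu$.

\subsection{The inversion relation}

For the monodromy matrix of $m$ sites and $\alpha,\alpha'\in\{x,y,z\}$ put
\[
\cL^{(m)}_{\alpha'\alpha}(u)=\tfrac12\tr_h\big(\sigma_h^{\alpha'}\cT(u)\,
\sigma_h^{\alpha}\,\cT(u)^{-1}\big).
\]
Let $\delta=\frac12\min(\la,K'-\la)$. Let $-\log\vartheta(u)$ be the Green
function of the annulus $\{|\Re u|<\delta\}/2iK\ZZ$ with the singularity
$-\log|u|$ at $0$. Thus $\vartheta<1$ inside the annulus.

\stat{Lemma 3}{For $|\Re u|<\delta$ one has, in the operator norm,
\[
\|\cL^{(m)}_{\alpha\alpha}(u)\|\le\vartheta(u)^m,\qquad
\|\cL^{(m)}_{\alpha'\alpha}(u)\|\le Cm\,\vartheta(u)^{m-1}.
\]}

The proof uses the fusion of \cite{KRS} and is given in Appendix A. By the
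crossing symmetry, $R_{1j}(u)R_{2j}(u+\la)$ acts on $\CC^2\ot\CC^2=M_2$ as
$X\mapsto\varrho(u)R(u)XR(u)^{-1}$. Taking the trace over both auxiliary spaces,
we get
\begin{equation}\label{inv}
\hat T_N(u)\hat T_N(u+\la)=1+{\cal Y}(u),\qquad
{\cal Y}=\sum_\alpha\cL^{(N)}_{\alpha\alpha},\qquad
\|{\cal Y}(u)\|\le3\vartheta(u)^N .
\end{equation}
This is the inversion relation of \cite{St,Ba} with a bound on the remainder. An
estimate in the Hilbert--Schmidt norm is used in \cite{IMP}. The description of
eigenvalues by their zeros, which we use next, is that of \cite{KZ}.

\subsection{Counting the zeros}

\stat{Proposition 4}{Let $e_N=-N\kappa'(0)$. There is $c_0>0$ such that for large
$N$ there exists a projection $\Pi_N$ of rank two, commuting with all $T_N(u)$,
for which $T_N(0)\Pi_N=\Pi_N$ and
\[
\sup_{u\in\St}\|(\hat T_N(u)-1)\Pi_N\|+\|(H_N-e_N)\Pi_N\|\le e^{-c_0N},\qquad
(H_N-e_N)(1-\Pi_N)\ge c_0(1-\Pi_N).
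\]}

\proof Take $N$ so large that $3\vartheta^N<1$ for $|\Re u|\le\delta/2$. By
(\ref{adj}) the commuting operators $\hat T_N(u)$ are normal. A joint eigenvalue
$f(u)$ is $2iK$-periodic and satisfies $f(\la-\bar u)=\overline{f(u)}$. By
(\ref{inv}) it has no zeros within the distance $\delta/2$ from the boundary of
$\St$. The number of its zeros in the annulus $\St/2iK\ZZ$ is the corresponding
eigenvalue of
\[
\cN=-\frac1{\pi i}\int_0^{2iK}T_N(u)^{-1}T_N'(u)\,du .
\]

Let $k$ decrease to $0$ with $\mu$ and $N$ fixed. The ratio $\delta/K$ increases,
so the maximum of $\vartheta$ on the imaginary axis decreases. Hence $\cN$
remains well defined and depends continuously on $k$. In the limit we have
$K\to\pi/2$, $\wb,\wd\to0$ and $\wc\to e^{-u}$ near the imaginary axis. Thus
$T_N(u)\to T_N(0)e^{-u\cN_0}$ and $\cN\to\cN_0$, where $\cN_0$ counts the
antiparallel neighbours. The operator $\cN$ has integer spectrum and commutes
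with the shift. Therefore its kernel, like that of $\cN_0$, is two-dimensional
and consists of shift invariant vectors. Let $\Pi_N$ project onto this kernel.

Write $f=B\exp(\log(1+{\cal Y}))^\sharp$, where ${\cal Y}$ now denotes the
eigenvalue. The exponent and its derivative are exponentially small on $\St$, and
$|B|=1$ on the boundary. If $f$ has no zeros, $B$ is constant, and $f(0)=1$ gives
the first estimate. In general the eigenvalue of $H_N-e_N$ is $-\Re f'(0)/f(0)$.
Up to an exponentially small term, it is the sum over the zeros of $f$ of the
Poisson kernel of the annulus with pole at $0$. The zeros stay in a compact part
of the annulus, so each of them contributes at least a positive constant.\qed

\section{Vertex Operators}

\subsection{The ground states}

Let $\A=\A_-\ot\A_+$ be the $C^*$-algebra of the infinite chain, cut between the
sites $0$ and $1$. We use the following theorem of Matsui \cite{Ma}. If $H$ is a
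translation invariant finite range Hamiltonian and a state $\omega$ satisfies
\begin{equation}\label{gap}
\omega(A^*[H,A])\ge c_0\big(\omega(A^*A)-|\omega(A)|^2\big)
\end{equation}
for some $c_0>0$ and all local $A$, then $\omega$ is quasi-equivalent to a
product of states of $\A_-$ and $\A_+$. Inequality (\ref{gap}) also says that the
ground state of the GNS Hamiltonian is nondegenerate, so $\omega$ is pure. Hence
its GNS space is a product $\H_-\ot\H_+$ of irreducible representations of
$\A_\mp$.

\stat{Proposition 5}{Every limit point of unit vectors in the range of $\Pi_N$ is
a convex combination of two states, each of which satisfies (\ref{gap}) and is
itself a limit of unit vectors $\Omega^{(N)}$ in the range of $\Pi_N$.}

\proof Identify the range of $\Pi_N$ with $\CC^2$. Pass to a subsequence along
which $\Pi_NA\Pi_N$ tends to a matrix $\mathsf m(A)$ for all local $A$. Here $A$
may be replaced by its average $\bar A$ over the translations of the ring. For
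self-adjoint $A$ we have $\|[\bar A,[H_N,\bar A]]\|=O(1/N)$, so the gap gives
$\|(1-\Pi_N)\bar A\Pi_N\|^2=O(1/N)$. Since $[\bar A,\bar B]=O(1/N)$, the matrices
$\mathsf m(A)$ commute. Choose a basis in which they are diagonal. If
$\Omega^{(N)}$ is a basis vector and $\omega$ is the corresponding diagonal
entry, then $\|\Pi_NA\Omega^{(N)}\|\to|\omega(A)|$, and (\ref{gap}) follows from
Proposition 4.\qed

It suffices to prove Theorem 1 for such a state $\omega$, which we now fix.

\subsection{The half-line operators}

Put $\zeta=e^{-\pi u/2K}$ and $x=e^{-\pi\la/2K}$, and let $\H=\H_+$.

\stat{Proposition 6}{There are an operator $D$ on $\H$ with spectrum in
$\ZZ_{\ge0}$ and contractions $\Phi_a(u)=\zeta^D\Phi_a(0)\zeta^{-D}$, $a=\pm$,
holomorphic inside $\St$ and weakly continuous on $\St$, with the following
properties.

(i) For imaginary $u$, and with a fixed sign in the last relation,
\[
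\Phi_a(u+\la)=\Phi_a(u)^*,\quad\Phi_a(u)^*\Phi_b(u)=\delta_{ab},\quad
\sum_a\Phi_a(u)\Phi_a(u)^*=1,\quad\Phi_a(u+2iK)=\pm a\,\Phi_a(u).
\]

(ii) For $A\in\A_+$ one has $\Phi_a(0)A\Phi_b(0)^*=e_{ab}\ot A$, where $e_{ab}$
acts on the site $1$ and $A$ is shifted. Moreover
$\omega(A)=\av A:=\tr(\Omega^2A)$, where $\Omega=x^D/(\tr x^{2D})^{1/2}$.

(iii) For $u_1\in\St$ and imaginary $u_2$,
\begin{equation}\label{exch}
\Phi_a(u_1)\Phi_b(u_2)=\sum_{a',b'}\Phi_{b'}(u_2)\Phi_{a'}(u_1)\,
\hat R(u_1-u_2)^{a'b'}_{ab}.
\end{equation}

(iv) The operators $T(u)X=\sum_a\Phi_a(u)X\Phi_a(u)$ on the space $\cF$ of
Hilbert--Schmidt operators on $\H$ are commuting contractions, unitary for
imaginary $u$. One has $T(u)^*=T(\la-\bar u)$ and $T(u)\Omega=\Omega$. For a
dense set of $X$, the function $T(u)X$ extends holomorphically to
$|\Re u|<\delta$.}

\proof {\it Step 1: half-line homomorphisms.} For imaginary $u$ let $U_I$ be the
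unitary monodromy matrix $\hat\cT(u)$ of an interval $I$. For local
$X\in M_2\ot\A_+$ and $B\in\A_-$ put
\[
\Theta^+_u(X)=\lim_{m\to\infty}U_{[1,m]}XU_{[1,m]}^*,\qquad
\Theta^-_u(B)=U_{[-m,0]}BU_{[-m,0]}^*\quad(m\mbox{ large}).
\]
By Lemma 3 the part of $U_{[1,m]}XU^*_{[1,m]}$ acting nontrivially on $M_2$ is
exponentially small in $m$, and only this part changes when $m$ grows. So the
limit exists and lies in $\A_+$. Written with $\cT^{-1}$ in place of $U^*$, both
expressions are holomorphic for $|\Re u|<\delta$.

The maps $\Theta^+_u:M_2\ot\A_+\to\A_+$ and $\Theta^-_u:\A_-\to M_2\ot\A_-$ are
isomorphisms. Indeed, their inverses are $B\mapsto U^*_{[1,m]}BU_{[1,m]}$ and
$X\mapsto\lim U^*_{[-m,0]}XU_{[-m,0]}$. The last limit exists because $U^*$ is
the monodromy matrix at $-u$ with the sites reversed. For $u=0$ the maps
$\Theta^\pm_u$ are the shifts.

{\it Step 2: the cut transfer matrix.} Identify the site $j\le0$ with $N+j$, and
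let $B=B_-B_+$ be local. By Proposition 4,
$\hat T_N(u)^*\Omega^{(N)}=\Omega^{(N)}+o(1)$. Also
$\hat\cT_{ab}B\hat T_N^*=\sum_c[\hat\cT(e_{bc}\ot B)\hat\cT^*]_{ac}$. Therefore,
uniformly on the imaginary axis,
\begin{equation}\label{cut}
\hat\cT_{ab}(u)B\Omega^{(N)}=\sum_c\Theta^-_u(B_-)_{ac}\,
\Theta^+_u(e_{bc}\ot B_+)\,\Omega^{(N)}+o(1).
\end{equation}
By (\ref{adj}) and the maximum principle, the functions
$(A\Omega^{(N)},\hat\cT_{ab}(u)B\Omega^{(N)})$ converge uniformly on $\St$. The
limits define contractions $T_{ab}(u)$ on the GNS space, holomorphic inside $\St$
and weakly continuous on it. They satisfy
\[
T_{ab}(u)^*=T_{ab}(\la-\bar u),\qquad T_{ab}(u+2iK)=ab\,T_{ab}(u).
\]
The sum $T(u)=T_{++}(u)+T_{--}(u)$ fixes the GNS vector $\Omega$.

For imaginary $u$, (\ref{cut}) gives $T(u)B\Omega=\Theta_u(B)\Omega$, where
$\Theta_u=({\rm id}\ot\Theta^+_u)(\Theta^-_u\ot{\rm id})$ is an automorphism of
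$\A$. Since $T(u)^*\Omega=\Omega$, the state $\omega$ is invariant, and $T(u)$ is
the unitary operator implementing $\Theta_u$. These operators commute because the
$T_N(u)$ do. This proves (iv), except for the formula for $T(u)$.

An irreducible representation of $M_2\ot\A_+$ is the product of $\CC^2$ and an
irreducible representation of $\A_+$. A tensor product of irreducible
representations determines its factors. Hence $\Theta_u^\mp$ are implemented
separately, by unitary operators $W(u):\H_-\to\H_-\ot\CC^2$ and
$V(u):\CC^2\ot\H_+\to\H_+$. After a choice of phase $T(u)=\sum_aW_a\ot V_a$, and
(\ref{cut}) becomes $T_{ab}=W_a\ot V_b$. Applying $V_a^*$ to the equality
$T(u)\Omega=\Omega$, we obtain
\begin{equation}\label{rot}
T_{ab}(u)=W_a(u)\ot V_b(u),\qquad (W_a(u)\ot1)\Omega=(1\ot V_a(u)^*)\Omega
\qquad(\Re u=0).
\end{equation}

{\it Step 3: the grading.} Let $E_\mp$ be the support projections of $\Omega$ in
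$\H_\mp$. By (\ref{rot}), $(1-E_-)T_{ab}(u)E_-=0$ and $E_+T_{ab}(u)(1-E_+)=0$ on
the imaginary axis, hence on all of $\St$. Taking $u=0$ and $u=\la$, we see that
$E_-$ commutes with $W_a(0)$ and $E_+$ with $V_b(0)$. These operators implement
the shifts, so with their adjoints they act irreducibly. Thus $E_\mp=1$, and
$\Omega=\sum_j\Omega_j|j\rangle\ot|j\rangle$ with $\Omega_j>0$ in suitable
orthonormal bases.

For $p=(a,j,l)$ put $\bar p=(a,l,j)$, $t_p=\Omega_j/\Omega_l$ and
$V_p=\langle j|V_a|l\rangle$, and define $W_p$ in the same way. Then (\ref{rot})
says that $W_p=t_p\overline{V_p}$, and that the matrix elements of $T_{ab}$ are
$T_{pq}=W_pV_q$. For imaginary $u$ it follows that
\[
T_{pq}(u+\la)=\overline{W_{\bar p}V_{\bar q}}=(t_q/t_p)\,T_{\bar q\bar p}(u),
\qquad T_{\bar q\bar p}(u+\la)=(t_q/t_p)\,T_{pq}(u).
\]
So $T_{pq}\pm T_{\bar q\bar p}$ is multiplied by $\pm t_q/t_p$ under the shift by
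$\la$. Expanding in powers of $\zeta$, we find
\begin{equation}\label{mode}
T_{pq}(u)=T_{\bar q\bar p}(u)=T_{pq}(0)\,\zeta^n,\qquad x^n=t_q/t_p,
\end{equation}
whenever $T_{pq}$ is not identically zero. Here $n$ is an integer, which is even
exactly when $p$ and $q$ have the same spin index.

Let $V_p$ now refer to $u=0$. The first equality in (\ref{mode}) shows that
$t_qV_q$ is a fixed multiple of $\overline{V_{\bar q}}$. Applying this twice, we
see that the factor has modulus one, and we make it $1$ by changing the phase of
$V(0)$. Then $W_a(0)=V_a(0)^t$. If $V_q\ne0$, the choice $p=\bar q$ in
(\ref{mode}) gives $t_q=x^{n_q}$ with an integer $n_q$. For general $p$, the same
formula shows that $(-1)^{n_q}$ is a fixed sign times the spin index of $q$.

By irreducibility, all the ratios $\Omega_j/\Omega_l$ are integer powers of $x$.
This defines $D$. Put $\Phi_a(u)=\zeta^DV_a(0)\zeta^{-D}$. The equality
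$t_qV_q=\overline{V_{\bar q}}$ means that $\Phi_a(u+\la)=\Phi_a(u)^*$ for
imaginary $u$. By the three lines theorem $\|\Phi_a(u)\|\le1$ on $\St$. Identify
$\H_-\ot\H_+$ with $\cF$. Then (\ref{mode}) reads
$T_{ab}(u)X=\Phi_b(u)X\Phi_a(u)$. In particular $\Phi(u)$ is proportional to
$V(u)$ and implements $\Theta_u^+$. This proves (i), (ii) and (iv).

{\it Step 4: the commutation relation.} For imaginary $u_1,u_2$ the two sides of
(\ref{exch}) are unitary maps $\CC^2\ot\CC^2\ot\H\to\H$. By the Yang--Baxter
equation they implement the same isomorphism $M_2\ot M_2\ot\A_+\to\A_+$. Hence
they differ by a phase.

By homogeneity we may take $u_2=0$ and $u_1=v$. Neither side vanishes identically
in $a,b$ at any point of $\St$. To see this, multiply the left side by
$\Phi_b(0)^*$ on the right and sum over $b$; multiply the right side with $a=b=+$
by $\Phi_+(0)^*$ on the left. So the two sides are proportional on $\St$, and
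their ratio $\tau(v)$ is holomorphic, periodic and free of zeros.

For imaginary $v$, write the relation for $\Phi_b(0)\Phi_{a'}(v)$, with its
phase. Multiply it by $\Phi_a(v)^*$ on the left and by $\Phi_{a'}(v)^*$ on the
right, and sum over $a'$. By the crossing symmetry the result is the relation at
$v+\la$ with the same phase. Thus $|\tau|=1$ on both boundary lines, and
$\tau=\tau(0)=1$.\qed

\section{The Scaling Limit and the Upper Bound}

From now on the spectral parameter is measured in units of $\la/\pi$. So $\la$ is
replaced by $\pi$, and $K$ by $\ell$. The modulus $k$ is close to $1$. The
constants, including those in the signs $\lesssim$ and $\asymp$, depend on $\mu$
only, unless stated otherwise. We put
\[
\beta=\eta/4,\qquad \|t\|={\rm dist}(t,2\ell\ZZ).
\]

Homogeneity gives $\Omega^s\Phi_a(u)=\Phi_a(u+s\pi)\Omega^s$. For a bounded
operator $Y$ we define
$\av{Y\Phi_a(v+s\pi)}=\tr(Y\Omega^s\Phi_a(v)\Omega^{2-s})$, where $v\in\St$ and
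$0\le s\le2$. By H\"older's inequality, $\av{Y\Phi_a(v)}$ is then bounded by
$\|Y\|$ for $0\le\Re v\le3\pi$. It is holomorphic inside this strip and
continuous up to the boundary, and
\begin{equation}\label{kms}
\av{Y\Phi_a(v+2\pi)}=\av{\Phi_a(v)Y}\qquad(v\in\St).
\end{equation}

\subsection{The $R$-matrix and the two-point function}

As $k\to1$, the relation (\ref{exch}) becomes trigonometric, as for the type I
operators of the scaling algebra \cite{KLP,JKM}. We need this in a uniform form.
Let $F(v)=\sum_a\av{\Phi_a(0)\Phi_a(v)}$. By Proposition 6 and (\ref{kms}),
\begin{equation}\label{Feq}
F(\pi)=1,\qquad F(2\pi-v)=F(v),\qquad F(v+2\pi)=\hat r_0(v)F(v).
\end{equation}

\stat{Lemma 7}{There are $0<\gamma<\beta$ and $\delta_1>0$ such that the
following holds for $t=\Im v$ with $0\le\pm t\le2\ell$. If $|\Re v|\le\delta_1$,
then
\[
\hat R(v)=\exp(\mp2\pi i\beta\,\sigma^y\ot\sigma^y)+O(e^{-\gamma\|t\|}),\qquad
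[\hat R(v),\sigma^y_1+\sigma^y_2]=O(e^{-\gamma(2\ell-|t|)}).
\]
If $0\le\Re v\le2\pi$, then $F(v)\ne0$ and
\[
F'(v)/F(v)=\pm i\beta+O(e^{-\gamma\|t\|}),\qquad |F(v)|\asymp e^{-\beta|t|}.
\]}

The proof is in Appendix B. Let
$\sigma=\sigma^z_1=\sum_aa\,\Phi_a(0)\Phi_a(\pi)$. By Proposition 6(i),
\begin{equation}\label{P0}
|\av\sigma|=|F(\pi+2i\ell)|\asymp\xi^{-\eta/2}.
\end{equation}
This is the order of magnitude of the Baxter--Kelland polarization, obtained as
in \cite{JMN}. The function $\varphi(v)=F(v+2i\ell)/F(\pi+2i\ell)$ is
proportional to $\sum_aa\av{\Phi_a(0)\Phi_a(v)}$. It satisfies $\varphi(\pi)=1$,
$\varphi(2\pi-v)=\varphi(v)$ and $\varphi(-v)=\hat r_z(v)\varphi(v)$ for
imaginary $v$. Since $F$ has the period $4i\ell$,
\begin{equation}\label{phi}
|\varphi(v)|\asymp e^{\beta|\Im v|}\qquad(0\le\Re v\le2\pi,\ |\Im v|\le2\ell).
\end{equation}

\subsection{The spectrum of $T(u)$}

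Diagonalize the family $T(u)$ on $\cF$. On almost every fibre it acts by a
periodic function $f(u)$, holomorphic and bounded by $1$ in the strip, with
$f(\pi-\bar u)=\overline{f(u)}$. By Proposition 6(iv), $f$ continues
holomorphically to $|\Re u|<\delta$ and satisfies
$f(u)\overline{f(-\bar u)}=1$ there. In the new units $\delta$ depends on $\mu$
only. So $f$ is a Blaschke product whose zeros $w$ satisfy
$\delta\le\Re w\le\pi-\delta$. It extends to a meromorphic function with
$f(u+\pi)f(u)=1$, and
\[
\frac{f'(u)}{f(u)}=\sum_w\frac{\sin\Re w}{2\sin\frac{u-w}2\,\sin\frac{u+\bar w}2},
\qquad
|f(\pi/2)|^2=\prod_w\frac{\cosh\Im w-\sin\Re w}{\cosh\Im w+\sin\Re w}.
\]
Here all periodic copies of the zeros are included. Put
$E(t)=\sum_we^{-|t-\Im w|}$. Then $E(t')\le e^{|t-t'|}E(t)$ and
\begin{equation}\label{E}
-f'(it)/f(it)\asymp E(t),\qquad |f(\pi/2)|\le e^{-c_0E(0)} .
\end{equation}

Fix a small $\epsilon_0>0$. For $1\le L\le\ell$ let $P_L$ project onto the fibres
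for which $E(t)\le\epsilon_0$ on $[-L,L]$. These include the fibres with
$E(0)\le\epsilon_0e^{-L}$. On such a fibre, $f$ has no zeros or poles with
$|\Im u|\le L+1$, and $|f'/f|\lesssim\epsilon_0e^{|\Im u|-L}$ there. Hence its
winding number is zero, and
\begin{equation}\label{void}
f=\pm\exp(l_++l_-),\qquad |l_\pm(u)|\lesssim\epsilon_0e^{\pm\Im u-L}
\qquad(|\Im u|\le L),
\end{equation}
where $l_\pm$ is a series in positive powers of $e^{\mp iu}$. The constant factor
is a sign because $f(u+\pi)f(u)=1$. We write $P_L=P_L^++P_L^-$ according to this
sign.

\subsection{Splitting of the spin operator}

For $0\le\Re u_1\le\Re u_2\le2\pi$ consider the vector
\[
\chi(u_1,u_2)=\sum_aa\,\Phi_a(u_1)\Phi_a(u_2)\Omega\ \in\ \cF .
\]
Each term is to be read as
$\Omega^{s_0}\Phi_a(v_1)\Omega^{s_1}\Phi_a(v_2)\Omega^{s_2}$, where
$v_j=u_j-\frac12\Re u_j\in\St$. The exponents $s_j$ are nonnegative and their sum
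is $1$, so $\|\chi\|\le2$ by H\"older's inequality. The matrix elements of $\chi$
are monomials times absolutely convergent power series in $\zeta_2/\zeta_1$. Thus
$\chi$ is holomorphic inside its domain and weakly continuous on it.

Put $\psi=\chi(\pi/2,3\pi/2)=\Omega^{1/2}\sigma\Omega^{1/2}$. From
$\Phi_a(0)^*\Omega=\Omega\Phi_a(0)$ and Proposition 6(ii) we get
$\omega(\sigma^z_1\sigma^z_{n+1})=\tr(\Omega\sigma^z_1\Omega\sigma^z_n)$. Also
$T(\pi/2)$ maps $\Omega^{1/2}\sigma^z_j\Omega^{1/2}$ to
$\Omega^{1/2}\sigma^z_{j+1}\Omega^{1/2}$. Therefore
\begin{equation}\label{G}
G(n):=\omega(\sigma^z_1\sigma^z_{n+1})=(\psi,T(\pi/2)^{n-1}\psi).
\end{equation}

Let $g(u_1,u_2)=\chi(u_1,u_2)/\varphi(u_2-u_1)$. By (\ref{exch}) and homogeneity,
$g$ is symmetric on the set $\Re u_1=\Re u_2$. So it extends to a symmetric
holomorphic function on the product of the strips $0\le\Re u_j\le2\pi$. For
imaginary $u_1$ we have $T(u_1)^{-1}X=\sum_a\Phi_a(u_1)^*X\Phi_a(u_1)^*$, and
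hence
\[
T(u_1)^{-1}\chi(u_1,u_2)=\sum_aa\,\Phi_a(u_2)\,\Omega\,\Phi_a(u_1)^*
=\chi(u_2,u_1+2\pi).
\]
Together with (\ref{phi}), this gives the two properties on which the proof
rests:
\begin{equation}\label{key}
g(u_1+2\pi,u_2)=T(u_1)^{-1}g(u_1,u_2),\qquad
\|g(u_1,u_2)\|\lesssim e^{-\beta|\Im(u_1-u_2)|}\quad(|\Im u_j|\le\ell).
\end{equation}

\stat{Proposition 8}{For $1\le L\le\ell$ one has
$\|P_L^+\psi\|\lesssim e^{-2\beta L}$ and $\|P^-_L\psi\|\lesssim e^{-L}$.}

\proof On the range of $P_L$ define the multiplication operator
\[
h(u)=\exp\Big(-\frac{(u-iL)\,l_+(u)+(u+iL)\,l_-(u)}{2\pi}\Big).
\]
By (\ref{void}), $h^{\pm1}$ are uniformly bounded for $0\le\Re u\le2\pi$ and
$|\Im u|\le L$, and $h(u+2\pi)=\pm f(u)^{-1}h(u)$. By (\ref{key}) the function
$h(u_1)^{-1}h(u_2)^{-1}P^+_Lg$ is $2\pi$-periodic in each variable. Therefore
\begin{equation}\label{exp}
P_L^+g(u_1,u_2)=h(u_1)h(u_2)\sum_{m,n\in\ZZ}p_{mn}\,e^{-imu_1-inu_2}.
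\end{equation}
Compute the Fourier coefficients on the lines $\Im u_1=\pm L$, $\Im u_2=\pm L$,
with the signs of $m$ and $n$. If $mn\le0$, the two signs can be taken opposite.
Then (\ref{key}) gives
\begin{equation}\label{coef}
\|p_{mn}\|\lesssim e^{-(|m|+|n|+2\beta)L}\quad(mn\le0),\qquad
\|p_{mn}\|\lesssim e^{-(|m|+|n|)L}\quad(mn>0).
\end{equation}
Since $\psi=g(\pi/2,3\pi/2)$ and $2\beta<1$, we obtain
\begin{equation}\label{p00}
P_L^+\psi=p_{00}+O(e^{-L}),
\end{equation}
which proves the first bound. For $P_L^-$ the same function is antiperiodic. The
indices $m,n$ are then half-integers, and the second estimate in (\ref{coef})
holds for all of them.\qed

We can now prove the upper bound in Theorem 1. By Proposition 8, the spectral
measure of $\psi$ gives the set $\{E(0)\le s\}$ a mass
$\lesssim(s+1/\xi)^{\eta}$. By (\ref{E}) and (\ref{G}),
$|G(n)|\lesssim\min(n,\xi)^{-\eta}$.

The number $f(\pi/2)$ is real, and on the range of $P_L$ its sign is the one in
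(\ref{void}). So the same argument shows that the fibres with $f(\pi/2)<0$
contribute $O(\min(n,\xi)^{-2})$ to $G(n)$. On the range of $P_L^+$ we have
$f(\pi/2)\ge1-Ce^{-L}$. Hence the lower bound in Theorem 1 follows from the next
statement.

\stat{Proposition 9}{There is $A$ such that
$\|P_L^+\psi\|\gtrsim e^{-2\beta L}$ for all integers $L$ with
$A\le L\le\ell-A$.}

Indeed, if $L=\lceil\log n\rceil\le\ell-A$, the range of $P_L^+$ contributes
$\gtrsim n^{-\eta}$ to (\ref{G}). Otherwise $n\gtrsim\xi$, and the vector $\Omega$
contributes $|(\Omega,\psi)|^2=\av\sigma^2\asymp\xi^{-\eta}$, by (\ref{P0}). In
both cases the negative contribution is negligible for $n\ge n_0$ and $k\ge k_0$.

\section{The Lower Bound}

It is enough to prove that $\liminf e^{2\beta L}\|p_{00}\|>0$ along every
sequence of states $\omega$ and integers $L$ such that $L\to\infty$ and
$\ell-L\to\infty$. This follows from (\ref{p00}). In this section $o(1)$ refers
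to such a sequence, all other parameters being fixed.

\subsection{Words}

Pass to the eigenbasis of $\sigma^y$. For $s=\pm1$ and real $t$ put
\[
\Psi_s(u)=\frac{\Phi_+(u)+is\,\Phi_-(u)}{\sqrt2},\qquad\Psi_s[t]=\Psi_s(it),
\qquad\mbox{so that}\quad\Psi_s[t]^*=\Psi_{-s}(\pi+it).
\]
For a list $\bt=(t_1,\dots,t_n)$, the products
$\Psi_{s_1}[t_1]\cdots\Psi_{s_n}[t_n]$ form a unitary map
$\Psi[\bt]:(\CC^2)^{\ot n}\ot\H\to\H$. A {\it word} is an expression
\[
Y=\Psi[\bt]\,A\,\Psi[\bt']^*
\]
with a rectangular matrix $A$. The entries of $\bt$ and $\bt'$ are its {\it
lines}. One has $\|Y\|=\|A\|$. The word has {\it charge} $Q$ if $A$ raises
$\sum s_j$ by $Q$. By (\ref{exch}) each list can be reordered, at the cost of
multiplying $A$ by a unitary product of matrices $\hat R$.

For $0\le\Re v\le\delta_1$, let $\cT$ and $\cT'$ be the products of the matrices
$\hat R(v-it_j)$ over the two lists. Then (\ref{exch}) gives
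\begin{equation}\label{move}
Y\Psi_s(v)=\sum_{s'}\Psi_{s'}(v)\,Y_{s's},
\end{equation}
where $Y_{s's}$ is the word with the same lists and the matrix
$[\cT^{-1}(1\ot A)\cT']_{s's}$. Suppose that $Y$ has charge $Q$, that
$0<\pm(\Im v-t_j)<2\ell$ for all its lines, and that
$\varepsilon=\sum_je^{-\gamma\|\Im v-t_j\|}\le1$. By Lemma 7,
\begin{equation}\label{twist}
\|Y_{s's}-\delta_{s's}\,e^{\pm2\pi i\beta sQ}\,Y\|\lesssim\varepsilon\|Y\| .
\end{equation}
Moreover, $Y_{s's}$ has charge $Q+s-s'$, up to a word of norm
$\lesssim\|Y\|\sum_je^{-\gamma(2\ell-|\Im v-t_j|)}$.

Call a sequence of words {\it admissible} if its lines lie in $[-L-O(1),L+O(1)]$,
with a bounded number of them in any unit interval. For admissible words and
$|\Im v|\le L+O(1)$, the last sum is $o(1)$.

The map $\Theta_y(Y)=\sum_s\Psi_s[y]\,Y\,\Psi_s[y]^*$ is a $*$-endomorphism of
the algebra of bounded operators on $\H$. It sends words to words and preserves
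their norm and charge. Proposition 6 gives
\begin{equation}\label{Theta}
\av{\Theta_y(Y)}=\av Y,\qquad T(iy)^{-1}(\Omega Y)=\Omega\,\Theta_y(Y),\qquad
(\Omega Z,\Omega Y)=\av{YZ^*}.
\end{equation}

\subsection{Three consequences of the difference equation}

The next three lemmas hold for arbitrary sequences of words, so they are uniform
in the choice of the words.

\stat{Lemma 10}{Let $Y$ be a word of charge $0$ with $\|Y\|\le1$. Suppose that
its lines lie on one side of $t_0$, at distances less than $2\ell$, and that
$\sum_je^{-\gamma\|t_0-t_j\|}\to0$. Then for fixed $t$
\[
\av{Y\,\Psi_s[t_0]\,\Psi_s[t_0+t]^*}=\tfrac12F(\pi+it)\av Y+o(1).
\]}

\proof Consider the bounded family
$\Gamma_{ab}(v)=\av{Y\Phi_a(it_0)\Phi_b(it_0+v)}$, $0<\Re v<3\pi$. Pass to a
subsequence along which these functions and $F$ converge locally uniformly. Let
$\Gamma_0=\Gamma_{++}+\Gamma_{--}$ and $\Gamma_y=\Gamma_{+-}-\Gamma_{-+}$. By
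(\ref{kms}), (\ref{twist}) and (\ref{exch}), the limits satisfy
\[
\Gamma_0(v+2\pi)=\hat r_0(v)\Gamma_0(v),\qquad
\Gamma_y(v+2\pi)=-\hat r_y(v)\Gamma_y(v)\qquad(0<\Re v<\delta_1).
\]
Put $z=\mu v/2\pi$ and $z_0=\mu/2$. In the limit
$-r_y/r_0=\tan(z-z_0)/\tan(z+z_0)$, by (\ref{trig}). Therefore $\Gamma_0/F$ and
$\tan(z-z_0)\Gamma_y/F$ extend to entire $2\pi$-periodic functions. They are
$O(e^{\beta|\Im v|})$ with $\beta<1$, so they are constant. Evaluating at $v=\pi$
we find $\Gamma_0=F\lim\av Y$ and $\Gamma_y=0$. The left side of the claim is
$\frac12(\Gamma_0-is\Gamma_y)(\pi+it)$.\qed

\stat{Lemma 11}{If $Y$ is admissible, has charge $\pm4$ and $\|Y\|\le1$, then
$\av Y=o(1)$.}

\proof Let $|y-\ell|\le(\ell-L)/2$ and $S_y=\sum_ss\,\Psi_s[y]\Psi_s[y]^*$. By
(\ref{Theta}) and (\ref{twist}),
\[
\av Y=\av{\Theta_y(Y)}=\cos(2\pi\eta)\av Y\mp i\sin(2\pi\eta)\av{YS_y}+o(1).
\]
By Lemma 10, $\av{S_{y'}S_y}\to0$ when $|y-y'|\to\infty$ in this range. So the
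average of $S_y\Omega$ over $y$ tends to zero. Since $\cos2\pi\eta\ne1$, the
claim follows.\qed

\stat{Lemma 12}{Let $Y$ be admissible, of charge $s=\pm1$, with $\|Y\|\le1$.
Suppose that all its lines lie in $(-\infty,L]$, with at most $q$ of them in any
unit interval. Then for fixed $\tau>0$
\[
|\av{Y\,\Psi_s[L+\tau]^*}|\le Cq^Ce^{-(\beta-\gamma/2)\tau}+o(1),
\]
where $C$ depends on $\mu$ only. The same bound holds with $\Psi_s[-L-\tau]^*$ if
the lines lie in $[-L,\infty)$.}

\proof Let $\Gamma(v)=\av{Y\Psi_s(iL+v)}$. Let ${\cal M}(v)$ be the supremum of
$|\Gamma(v)|$ over $s$ and over the words $Y$ with the given lists, charge $-s$
and $\|Y\|\le1$. It is bounded for $0\le\Re v\le3\pi$. Denote its upper limit
along the sequence by $\overline{\cal M}$. Put $\tau_0=C\log(2q)$. For
$0<\Re v<\delta_1$ and $\Im v\ge\tau_0$, the relations (\ref{move}),
(\ref{twist}) and (\ref{kms}) give
\[
|\Gamma(v)-e^{-2\pi i\beta}\Gamma(v+2\pi)|\lesssim
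q\,e^{-\gamma\Im v}{\cal M}(v+2\pi)+o(1).
\]

Apply the Cauchy formula with the kernel $ie^{i(1-\beta)v}/(e^{iv}-1)$ to the
rectangle $x_0\le\Re v\le x_0+2\pi$, $\tau_0\le\Im v\le\tau_*$, where
$0<x_0<\delta_1$. Away from its poles the kernel is $O(e^{-\beta|\Im v|})$. The
vertical sides cancel up to the error above. Take the upper limit and then let
$\tau_*\to\infty$. For $x_0<x'<x_0+2\pi$ and $\tau\ge\tau_0+1$ we get
\[
\overline{\cal M}(x'+i\tau)\lesssim e^{-\beta(\tau-\tau_0)}+q\int_{\tau_0}^\infty
e^{-\beta|\tau-\tau'|-\gamma\tau'}\,\overline{\cal M}(x_0+2\pi+i\tau')\,d\tau' ,
\]
with a constant depending also on $x'$ and $x_0$. Thus a bound
$Cq^Ce^{-\rho\tau}$ on the line $\Re v=x_0+2\pi$ gives a bound of the same form
on the inner lines, with $\rho$ replaced by $\min(\rho+\gamma,\beta-\gamma/2)$.
Start with $\rho=0$ and repeat, decreasing $x_0$ slightly each time. After
finitely many steps the rate is $\beta-\gamma/2$. It remains to take $\Re v=\pi$.
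The second case is symmetric.\qed

\subsection{Proof of Proposition 9}

Put $C_2=4/\gamma$ and $C_1=2(\beta C_2+2)/\gamma$, and fix an integer
$M>\beta(C_1+C_2)$. Let $B$ be a large number, to be chosen last, and let
$w=L-B$. The constants below do not depend on $B$.

{\it Step 1: isolating the constant mode.} Define the numbers $\alpha_j$ by
\[
\sum_j\alpha_jz^j=\prod_{n=1}^M\Big(\frac{z-e^{-n}}{1-e^{-n}}\Big)^{M+1}.
\]
Then $\sum\alpha_j=1$, and $\sum\alpha_jj^re^{-nj}=0$ for $1\le n\le M$ and
$0\le r\le M$. Let $a_1=-w+j$, $a_2=w-j'$ and
\[
\tilde\chi=\sum_{j,j'}\alpha_j\alpha_{j'}\,e^{\beta(j+j')}\,
\chi(\pi+ia_1,\pi+ia_2).
\]
We claim that
\begin{equation}\label{rich}
\|P_L^+\tilde\chi\|\lesssim e^{2\beta L}\|p_{00}\|+e^{-MB}+o(1).
\end{equation}

Consider (\ref{exp}) at the points $u_1=\pi+ia_1$, $u_2=\pi+ia_2$. By
(\ref{void}) and (\ref{coef}), we make an error $o(e^{-2\beta L})$ if we drop the
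terms with $m>0$ or $n<0$, omit $l_+$ in $h(u_1)$, and omit $l_-$ in $h(u_2)$.
Put $z_1=u_1+iL$ and $z_2=u_2-iL$. What remains is $e^{-2\beta L}$ times a
bounded holomorphic function of the four variables $e^{iz_1}$, $z_1e^{iz_1}$,
$e^{-iz_2}$, $z_2e^{-iz_2}$ in a fixed polydisc. At our points all four are
$O(Be^{-B})$.

Expand this function to order $M$. The remainder is $O(e^{-MB})$. The
nonconstant terms are annihilated by the summation with $\alpha_j\alpha_{j'}$,
and the constant term gives $p_{00}$. Finally $\chi=\varphi g$, and by Lemma 7
\[
\varphi(i(a_2-a_1))=\varphi(2iw)\,e^{-\beta(j+j')}(1+o(1)),\qquad
|\varphi(2iw)|\lesssim e^{2\beta L}.
\]
This proves (\ref{rich}).

{\it Step 2: a filter.} For an integer $q$ put
\[
{\cal A}_j=\int_j^{j+1}\frac{1+T(iy)^{-1}}2\,dy,\qquad
{\cal F}_+=\prod_{0\le j<L}{\cal A}_j^{\,q},\qquad
{\cal F}_-=\prod_{-L\le j<0}{\cal A}_j^{\,q}.
\]
On a fibre, $|{\cal A}_j|^2\le1-\frac14\int_j^{j+1}|1-f(iy)|^2dy$. Outside the
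range of $P_L^+$, at least one of these integrals exceeds a positive constant.
Indeed, on the range of $P_L^-$ the function $f$ is close to $-1$ near $0$.
Outside the range of $P_L$ there is, by (\ref{E}), a unit interval on which the
phase of $f$ moves monotonically, with a speed that is $\gtrsim\epsilon_0$ and
varies only by a bounded factor. We can therefore choose $q\asymp B$ so that
\begin{equation}\label{filter}
\|(1-P_L^+){\cal F}_-{\cal F}_+\|\le e^{-MB}.
\end{equation}

{\it Step 3: a test vector.} Put $\tau_1=C_1B$, $\tau_2=C_2B$, $b_1=-w-\tau_1$,
$b_2=w+\tau_2$ and $Z=\Psi_+[b_1]\Psi_+[b_2]$. Then $\|\Omega Z\|=1$. We shall
prove that for large $B$
\begin{equation}\label{over}
|(\Omega Z,{\cal F}_-{\cal F}_+\tilde\chi)|\ge c_0e^{-\beta(\tau_1+\tau_2)}-o(1).
\end{equation}
Together with (\ref{filter}) and (\ref{rich}) this gives
\[
\liminf e^{2\beta L}\|p_{00}\|\ge c_0'\,e^{-\beta(C_1+C_2)B}-Ce^{-MB}.
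\]
The right side is positive for large $B$, so (\ref{over}) will complete the
proof.

We have $\chi(\pi+ia_1,\pi+ia_2)=\Omega(X+X_-)$, where
$X=\Psi_+[a_1]\Psi_+[a_2]$ and $X_-=\Psi_-[a_1]\Psi_-[a_2]$. By (\ref{Theta}), a
product of operators ${\cal A}_j$ maps $\Omega X$ to an average of vectors
$\Omega X'$, where $X'=\Theta_{y_1}\cdots\Theta_{y_r}(X)$ and the list
$\by=(y_1,\dots,y_r)$ has at most $q$ points in each interval $[j,j+1]$. The same
holds for $X_-$. The words $X_-'Z^*$ are admissible and have charge $-4$, so by
Lemma 11 they contribute $o(1)$. For $X$ we write
\[
{\cal F}_-{\cal F}_+=1-(1-{\cal F}_+)-(1-{\cal F}_-){\cal F}_+
\]
and consider the three terms in turn.

{\it The first term.} The operator $\Psi_+[a_1]$ commutes with the word
$\Psi_+[a_2]\Psi_+[b_2]^*$ up to $o(1)$. Using Lemma 10 twice, we get
\[
\av{XZ^*}=\tfrac14F(\pi+i(\tau_1+j))\,F(\pi+i(\tau_2+j'))+o(1).
\]
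By Lemma 7,
$e^{\beta j}F(\pi+i(\tau+j))=F(\pi+i\tau)(1+O(e^{-\gamma\tau}))$ for fixed $\tau$
and large $\ell$. So after the summation over $j,j'$ this term has modulus
$\asymp e^{-\beta(\tau_1+\tau_2)}$, up to $o(1)$, if $B$ is large.

{\it The form of the other terms.} Telescope the products ${\cal F}_\pm$. We
obtain sums, with $q$ summands for each unit interval of values of $y$, of
averages of
\[
\tfrac12\av{(X'-\Theta_y(X'))Z^*}=\tfrac12\av{\Theta_y(X')\,(\Theta_y(Z)-Z)^*}.
\]
Here we used (\ref{Theta}). By (\ref{move}),
$\Theta_y(Z)-Z=\Psi[y,b_1,b_2]\,C_y\,\Psi[y]^*$, where
\[
C_y=\big(1-\hat R_{01}(iy-ib_1)^{-1}\hat R_{02}(iy-ib_2)^{-1}\big)
(\,\cdot\,\ot e_+\ot e_+)
\]
and $e_+$ is the eigenvector of $\sigma^y$. Since $b_1<y<b_2$, the leading terms
of the two $R$-matrices cancel, and
\[
\|C_y\|\lesssim e^{-\gamma\|y-b_1\|}+e^{-\gamma\|y-b_2\|}.
\]
The operator $\Theta_y(X')(\Theta_y(Z)-Z)^*$ is a word with the lists
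$(y,\by,a_1,a_2)$ and $(y,b_1,b_2,\by)$, and its norm is at most $\|C_y\|$. It
has charge $0$ up to an error $O(e^{-\gamma(2\ell-L-|y|)})$, with a constant
depending on $B$. This remains true if $b_1$ or $b_2$ is moved to the front of
the second list. The sum of these errors over all summands is $o(1)$.

{\it The third term.} Here $-L\le y\le0$, and the sum of the norms $\|C_y\|$ is
$\lesssim qe^{-\gamma(\tau_1-B)}+o(1)$. Move $b_1$ to the front of its list. The
word becomes $\sum_sY_s\Psi_s[b_1]^*$, where $Y_s$ has charge $s$. By Lemma 12
the third term is
\[
\lesssim q^Ce^{-(\beta+\gamma/2)(\tau_1-B)}+o(1)\ \le\
q^Ce^{-B}e^{-\beta(\tau_1+\tau_2)}+o(1).
\]

{\it The second term.} Here $y$ and all the points of $\by$ lie in $[0,L]$, far
from $a_1$ and $b_1$. Replace $\hat R(iy-ib_1)$ in $C_y$ by its diagonal leading
term. The sum of the resulting errors is $o(1)$, and now
$\|C_y\|\lesssim e^{-\gamma\|y-b_2\|}$. The sum of these norms is
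$\lesssim qe^{-\gamma(\tau_2-B)}+o(1)$.

Move $a_1$ and $b_1$ to the fronts of their lists. The matrices which do this are
diagonal up to $o(1)$. So, up to $o(1)\|C_y\|$ and the errors already counted,
the word equals $\Psi_+[a_1]\,Y\,\Psi_+[b_1]^*$. Here $Y$ has charge $0$, norm at
most $\|C_y\|$, and the lines $y,\by,a_2,b_2$. Commute $\Psi_+[a_1]$ with $Y$ and
apply Lemma 10. The expectation becomes $\frac12F(\pi+i(\tau_1+j))\av Y$, up to
$o(1)\|C_y\|$. Now apply Lemma 12 to the line $b_2$ of $Y$. The second term is
\[
\lesssim q^Ce^{-\beta\tau_1}e^{-(\beta+\gamma/2)(\tau_2-B)}+o(1)\ \le\
q^Ce^{-B}e^{-\beta(\tau_1+\tau_2)}+o(1).
\]

Since $q\asymp B$, the first term dominates for large $B$. This proves
(\ref{over}), Proposition 9 and Theorem 1.\qed

\section{Discussion}

We finish with the limits of the result and some open questions.

Corollary 2 concerns the ground states of (\ref{xxz}) which are limits of XYZ
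ground states. The ground state of the massless chain is expected to be unique.
We have not proved this, nor identified our states with the limit of the ground
states of periodic XXZ chains. Theorem 1 does not depend on this question.

We have not shown that $n^\eta G(n)$ converges on the critical line. Its limit
should be the amplitude conjectured in \cite{L2}. By (\ref{p00}) the problem is
essentially to control the norm of the single vector $p_{00}$. The isotropic
point $\Delta=1$, where a logarithmic factor is expected, is not covered.

By Theorem 1 and (\ref{P0}), the ratio $G(\lfloor r\xi\rfloor)/\av\sigma^2$ stays
between two constant multiples of $\min(r,1)^{-\eta}$ as $k\to1$. So the
polarization normalizes the order parameter correctly in the massive scaling
limit, and any limit of the two-point function has the short distance dimension
$\eta/2$. This is the dimension predicted by the sine-Gordon description, and the
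proof includes the breather regime $\mu>\pi/2$. It would be interesting to
identify the limit with the traces of \cite{L1,KLP}. For this one needs an
analytic construction of the type II operators, which were not used here.

\appendix
\section{Proof of Lemma 3}

Conjugation fixes the unit matrix. Hence $\cL^{(m)}$ is the ordered product of
the $3\times3$ matrices $\cL_j$ of single sites. Each of them vanishes at $u=0$,
because $R(0)=\mathsf P$. Their entries change at most in sign under
$u\mapsto u+2iK$.

Let first $\la<K'/2$, so that $\delta=\la/2$. Put
$\mathsf M(u)=R_{1j}(u)R_{2j}(u+\la)$ and $\mathsf G=\check R_{12}(-\la)$. In the
basis $1,\sigma^\alpha$ of $M_2$, the matrix $\mathsf M/\varrho$ is block
triangular with the diagonal blocks $1$ and $\cL_j$. The matrix $\mathsf G$ is
diagonal. With $s=\snh\la$, its entries are
\[
g_0=0,\qquad g_z=2,\qquad g_x=(s^{-1}-ks)\snh2\la,\qquad
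g_y=(s^{-1}+ks)\snh2\la .
\]
The last three are positive, since $ks^2<1$. The Yang--Baxter equation gives
$\mathsf G\mathsf M(u)=R_{1j}(u+\la)R_{2j}(u)\mathsf G$. On the line
$\Re u=-\la/2$ we have $\mathsf M(u)^*=R_{2j}(-u)R_{1j}(-u-\la)$, and therefore
\[
\mathsf M^*\mathsf G\mathsf M=\varrho(u)\varrho(u+\la)\,\mathsf G
=|\varrho(u)|^2\,\mathsf G .
\]
So on this line $\cL_j$, and hence $\cL^{(m)}$, preserves the positive form
${\rm diag}(g_x,g_y,g_z)$. In particular
$\|\cL^{(m)}_{\alpha'\alpha}\|\le(g_\alpha/g_{\alpha'})^{1/2}$. The same bound
holds for $\Re u=\la/2$, because
$\cL^{(m)}_{\alpha'\alpha}(u)^*=\cL^{(m)}_{\alpha'\alpha}(-\bar u)$. The entries
are holomorphic between these lines and vanish to order $m$ at $u=0$. By the
maximum principle,
\begin{equation}\label{schwarz}
\|\cL^{(m)}_{\alpha'\alpha}(u)\|\le(g_\alpha/g_{\alpha'})^{1/2}\,\vartheta(u)^m .
\end{equation}

As $\la$ increases to $K'/2$, we have $g_y\to\infty$, while $g_x$ has a finite
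positive limit. So at $\la=K'/2$ the bound $C\vartheta^m$ persists for
$\alpha\ne y$, the diagonal bound persists, and $\cL_{y\alpha}=0$ for
$\alpha\ne y$. By this triangularity, each remaining entry
$\cL^{(m)}_{\alpha'y}$ is a sum of $O(m)$ terms of norm $O(\vartheta^{m-1})$.

Finally let $\la>K'/2$. The identity $\snh(u+K')=-1/(k\snh u)$ gives
\[
\wc(u)\,R(-u;K'-\la)=\sigma^y_2\,R(u;\la)\,\sigma^y_1 .
\]
Together with $[R,\sigma^y\ot\sigma^y]=0$ this shows that
$\cL_j(-u;K'-\la)=\mathsf E\,\cL_j(u;\la)$, where $\mathsf E={\rm diag}(-1,1,-1)$.
Moving $\mathsf E$ through $\cL_j$ conjugates the latter by $\sigma^y_j$. Hence
the entries of $\cL^{(m)}(u;\la)$ and $\cL^{(m)}(-u;K'-\la)$ have the same norms,
and (\ref{schwarz}) applies.\qed

\section{Proof of Lemma 7}

We use the units of Section 4. Put $z=\mu v/2\pi$, $z_0=\mu/2$ and
$\tilde p=e^{-2\mu\ell/\pi}$. Jacobi's imaginary transformation gives
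\[
\snh(\la v/\pi)=\frac{\tan z}{\sqrt k}\prod_{n\ge1}
\frac{(1-\tilde p^ne^{2iz})(1-\tilde p^ne^{-2iz})}
{(1+\tilde p^ne^{2iz})(1+\tilde p^ne^{-2iz})}.
\]
So in a fixed neighbourhood of the imaginary axis, for $|t|\le2\ell$, we have up
to errors $O(e^{-\mu(2\ell-|t|)/\pi})$
\begin{equation}\label{trig}
r_0=\frac{\sin(z_0+z)}{\sin z_0\cos z},\qquad
r_z=r_x=\frac{\sin(z_0-z)}{\sin z_0\cos z},\qquad
r_y=\frac{\tan(z_0-z)\cos(z_0+z)}{\sin z_0\cos z}.
\end{equation}
The operator $\sigma^y_1+\sigma^y_2$ annihilates the vectors $1$ and $\sigma^y$,
and preserves the span of $\sigma^x$ and $\sigma^z$. Hence it commutes with $R$
when $r_x=r_z$.

Fix $\gamma<\min(\beta,\mu/\pi)$. Since $\pi/2-z_0=2\pi\beta$, it follows from
(\ref{trig}) that for $0\le\pm t\le2\ell$
\[
r_0,\ -r_y=\frac{e^{\pm2\pi i\beta}}{\sin z_0}+O(e^{-\gamma\|t\|}),\qquad
r_z,\ r_x=\frac{e^{\mp2\pi i\beta}}{\sin z_0}+O(e^{-\gamma\|t\|}).
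\]
On the imaginary axis $\wd$ is purely imaginary. So $\Re(1\pm\wd)\ge1/2$ in a
smaller fixed neighbourhood, and the corresponding estimates hold for the
principal logarithms of $r_0$ and $r_z$. In particular
$\log\varrho=-2\log\sin z_0+O(e^{-\gamma\|t\|})$. Comparing Fourier coefficients,
we find
\[
\log\kappa(v)=\frac1{2\pi}\int_{-\infty}^\infty
\frac{\log\varrho(it')\,dt'}{\sin(v-it')}\qquad(0<\Re v<\pi).
\]
The kernel has total mass $1/2$ and decays as $e^{-|t-t'|}$. Shifting the contour
slightly to the left, we get $\log\kappa=-\log\sin z_0+O(e^{-\gamma\|t\|})$ near
the imaginary axis. This proves the statements about $\hat R$, and shows that
$\log\hat r_0=\pm2\pi i\beta+O(e^{-\gamma\|t\|})$ there.

The function $\log\hat r_0$ is odd and $4i\ell$-periodic. Write it as
$\sum_{n\ne0}y_ne^{\pi nv/2\ell}$ and put
\[
{\cal E}(v)=\sum_{n\ne0}\frac{y_n\,e^{\pi nv/2\ell}}{e^{\pi^2n/\ell}-1}.
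\]
This function is holomorphic for $0\le\Re v\le2\pi$, and
${\cal E}(v+2\pi)-{\cal E}(v)=\log\hat r_0(v)$. By (\ref{Feq}), $Fe^{-\cal E}$ is
holomorphic and doubly periodic. So it is a constant, which is not zero because
$F(\pi)=1$. Comparing Fourier coefficients again,
\[
\frac{F'(v)}{F(v)}=\frac1{8\pi}\int_{-\infty}^\infty
\frac{\log\hat r_0(it')\,dt'}{\sin^2\frac12(v-it')}\qquad(0<\Re v<2\pi).
\]
This kernel has total mass $1/2\pi$ and also decays as $e^{-|t-t'|}$. Small
shifts of the contour give $F'/F=\pm i\beta+O(e^{-\gamma\|t\|})$ uniformly on the
closed strip. Integration from $v=\pi$ yields $|F(v)|\asymp e^{-\beta|t|}$.\qed

\begin{thebibliography}{99}
\bibitem{Ba} R.~J.~Baxter, {\it Exactly Solved Models in Statistical Mechanics},
Academic Press, 1982.
\bibitem{BK} R.~J.~Baxter, S.~B.~Kelland, Spontaneous polarization of the
eight-vertex model, J. Phys. C 7 (1974) L403.
\bibitem{BFM} G.~Benfatto, P.~Falco, V.~Mastropietro, Extended scaling relations
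for planar lattice models, Commun. Math. Phys. 292 (2009) 569.
\bibitem{BM} G.~Benfatto, V.~Mastropietro, Renormalization group, hidden
symmetries and approximate Ward identities in the XYZ model in one dimension,
Rev. Math. Phys. 13 (2001) 1323.
\bibitem{DKLM} H.~Duminil-Copin, K.~K.~Kozlowski, P.~Lammers, I.~Manolescu,
Gaussian free field convergence of the six-vertex model with
$-1\le\Delta\le-1/2$, preprint (2026).
\bibitem{FIJKMY} O.~Foda, K.~Iohara, M.~Jimbo, R.~Kedem, T.~Miwa, H.~Yan, An
elliptic quantum algebra for $\widehat{sl}_2$, Lett. Math. Phys. 32 (1994) 259.
\bibitem{IMP} E.~Ilievski, M.~Medenjak, T.~Prosen, Quasilocal conserved operators
in the isotropic Heisenberg spin-1/2 chain, Phys. Rev. Lett. 115 (2015) 120601.
\bibitem{JKM} M.~Jimbo, H.~Konno, T.~Miwa, Massless XXZ model and degeneration of
the elliptic algebra ${\cal A}_{q,p}(\widehat{sl}_2)$, hep-th/9610079.
\bibitem{JKOS} M.~Jimbo, H.~Konno, S.~Odake, J.~Shiraishi, Quasi-Hopf twistors
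for elliptic quantum groups, Transform. Groups 4 (1999) 303.
\bibitem{JMN} M.~Jimbo, T.~Miwa, A.~Nakayashiki, Difference equations for the
correlation functions of the eight-vertex model, J. Phys. A 26 (1993) 2199.
\bibitem{JKMc} J.~D.~Johnson, S.~Krinsky, B.~M.~McCoy, Vertical-arrow correlation
length in the eight-vertex model and the low-lying excitations of the XYZ
Hamiltonian, Phys. Rev. A 8 (1973) 2526.
\bibitem{KLP} S.~Khoroshkin, D.~Lebedev, S.~Pakuliak, Elliptic algebra
${\cal A}_{q,p}(\widehat{sl}_2)$ in the scaling limit, q-alg/9702002.
\bibitem{KKMST} N.~Kitanine, K.~K.~Kozlowski, J.~M.~Maillet, N.~A.~Slavnov,
V.~Terras, A form factor approach to the asymptotic behavior of correlation
functions in critical models, J. Stat. Mech. (2011) P12010.
\bibitem{KZ} A.~Kl\"umper, J.~Zittartz, Eigenvalues of the eight-vertex model
transfer matrix and the spectrum of the XYZ Hamiltonian, Z. Phys. B 71 (1988)
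495.
\bibitem{KRS} P.~P.~Kulish, N.~Yu.~Reshetikhin, E.~K.~Sklyanin, Yang--Baxter
equation and representation theory I, Lett. Math. Phys. 5 (1981) 393.
\bibitem{L1} S.~Lukyanov, Free field representation for massive integrable
models, Commun. Math. Phys. 167 (1995) 183.
\bibitem{L2} S.~Lukyanov, Correlation amplitude for the XXZ spin chain in the
disordered regime, Phys. Rev. B 59 (1999) 11163.
\bibitem{LP} A.~Luther, I.~Peschel, Calculation of critical exponents in two
dimensions from quantum field theory in one dimension, Phys. Rev. B 12 (1975)
3908.
\bibitem{Ma} T.~Matsui, Boundedness of entanglement entropy and split property of
quantum spin chains, Rev. Math. Phys. 25 (2013) 1350017; arXiv:1109.5778.
\bibitem{Mc} B.~M.~McCoy, Spin correlation functions of the X-Y model, Phys. Rev.
173 (1968) 531.
\bibitem{Ry} K.~Ryan, The spin-1/2 Heisenberg XXZ chain and the Lorentz mirror
model with loop weight 2, arXiv:2608.21306.
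\bibitem{St} Yu.~G.~Stroganov, A new calculation method for partition functions
in some lattice models, Phys. Lett. A 74 (1979) 116.
\bibitem{FK} {\it Baxter's formulas for planar critical FK-percolation with $q>4$
and the isotropic antiferroelectric 6-vertex model}, arXiv:2612.13690.
\end{thebibliography}
\end{document}
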